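\documentclass{amsart}
\usepackage{amssymb,mathtools,esint}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Global $C^{1,\alpha}$-regularity for symmetric gradients]
{Global $C^{1,\alpha}$-regularity for nonlinear systems with symmetric gradients in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of the three-dimensional symmetric $p$-Laplace system have H\"older continuous gradients up to the boundary whenever $\sqrt2\le p\le 16/5$. The singular and the degenerate case are included, the Dirichlet data need not vanish, and no smallness of the data is assumed. In the same range we obtain global Calder\'on--Zygmund estimates for all integrability exponents above the natural one. Both results are shown for systems of Orlicz growth.
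\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the continuity of the strain in a basic model of plasticity with power growth, namely
\begin{equation}\label{eq:system}
\begin{aligned}
-\dv\big((\delta+|\eps u|)^{p-2}\eps u\big)&=f&&\text{in }\Omega,\\
u&=u_0&&\text{on }\partial\Omega.
\end{aligned}
\end{equation}
The unknown is a vector field $u$ on a bounded domain $\Omega\subset\R^n$, its symmetric gradient is $\eps u=\frac12(\nabla u+(\nabla u)^T)$, and $p>1$ and $\delta\ge0$ are parameters. We work in the physical dimension $n=3$. Our aim is to show that $\nabla u$, and with it the stress $A(\eps u)=(\delta+|\eps u|)^{p-2}\eps u$, is H\"older continuous on all of $\overline\Omega$.

We first recall what is known. If $\eps u$ is replaced by $\nabla u$, interior $C^{1,\alpha}$-regularity goes back to Uhlenbeck \cite{Uhl77} and Acerbi and Fusco \cite{AF89}. For zero boundary values it extends to the boundary \cite{CD89}. General Dirichlet data were treated only recently by Guan, Wang and Zhou \cite{GWZ26}, who need $|p-2|<\sqrt{4/5}$ if $n=3$. The interior theory rests on the fact that $|\nabla u|^p$ is a subsolution of a scalar equation. No such property is known for $|\eps u|^p$, and convexity alone does not exclude singularities in three dimensions \cite{SY00}.

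For the symmetric gradient, the natural second-order estimate
\[
(\delta+|\eps u|)^{\frac{p-2}2}\eps u\in W^{1,2}(\Omega)
\]
was proved for all $p$ and $u_0=0$ by Behn and Diening \cite{BD23}, following \cite{SS97,BR20}. It does not bound $\eps u$. In the plane, $C^{1,\alpha}$-regularity is known \cite{KMS99,DKS14}. For $n\ge3$ it is recorded as an open problem in \cite{BD23} and again in \cite{ISSV26}. The partial answers we know of are perturbative. Beir\~ao da Veiga \cite{BdV12} obtains $u\in W^{2,q}(\Omega)$, $q>n$, if $p\le2$ and $(2-p)\,C(q,\Omega)<1$, where $C(q,\Omega)$ is the constant in the $L^q$-estimate for the linear problem. Iandoli, Sciunzi, Spadaro and Vuono \cite[Corollary 1.6]{ISSV26} obtain interior $C^{1,\alpha}$-regularity for $p$ in a neighbourhood of $2$, which for $n=3$ is contained in $(5/3,17/8)$.

For power growth our result reads as follows. The version for Orlicz growth is Theorem~\ref{thm:orlicz}.

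\begin{theorem}\label{thm:p}
Let $\Omega\subset\R^3$ be a bounded $C^{1,\beta}$-domain with $0<\beta<1$, let $\delta\ge0$ and
\[
\sqrt2\le p\le \tfrac{16}{5}.
\]
Let $f\in L^q(\Omega)$ with $q>3$ and $u_0\in C^{1,\beta}(\overline\Omega)$. Then the weak solution of \eqref{eq:system} belongs to $C^{1,\alpha}(\overline\Omega)$ and
\[
\|\nabla u\|_{C^{0,\alpha}(\overline\Omega)}\le c\,\Big(\delta+\|f\|_{L^q(\Omega)}^{\frac1{p-1}}+\|\nabla u_0\|_{C^{0,\beta}(\overline\Omega)}\Big).
\]
Here $\alpha>0$ depends only on $\beta$ and $q$, and $c$ depends only on $\beta$, $q$ and $\Omega$.
\end{theorem}

A second gap pointed out in \cite{BD23} is the transfer of integrability from $F$ to the stress when $f=-\dv F$. The result of \cite{DK13} is local and covers a bounded range of exponents. For the values of $p$ above, Theorem~\ref{thm:orlicz} gives this transfer globally, in $C^1$-domains, and in every $L^q$ with $p'\le q<\infty$.

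Let us describe the proof. Write $Lu\coloneqq\dv\eps u$. We show that sufficiently smooth solutions of the homogeneous system satisfy the pointwise inequality
\begin{equation}\label{eq:cordes}
(2+\sqrt2)\,|Lu|^2\le|\nabla\eps u|^2 .
\end{equation}
In the opposite direction, we show that test fields on $\R^3$, and on the half-space with zero boundary values, satisfy
\begin{equation}\label{eq:intro-weighted}
\int\frac{|\nabla\eps u|^2}{|x|}\,dx\le\frac{17}{5}\int\frac{|Lu|^2}{|x|}\,dx.
\end{equation}
The weight $|x|^{-1}$ is critical for the continuity of $\nabla u$. Since $17/5<2+\sqrt2$, there is room for a slightly more singular weight, and H\"older continuity follows.

This scheme, including the use of spherical harmonics to prove weighted inequalities, is due to Cordes \cite{Cor56} and was developed for systems by Koshelev \cite{Kos95}. In \cite{GWZ26} it is applied to the $p$-Laplace system. There the linear operator is the Laplacian, which commutes with odd reflection. The operator $L$ does not, and the half-space case of \eqref{eq:intro-weighted} is our main step. It comes from an exact identity (Lemma~\ref{lem:identity}) that reduces the question to the two scalar functions $x\cdot u$ and $\dv u$. The second ingredient, \eqref{eq:cordes}, comes from a sharpening of the bound $|Lu|\le|p-2||\nabla\eps u|$ used in \cite{BdV12,ISSV26}.

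We do not settle the problem for all $p\in(1,\infty)$, and we do not claim that our interval is optimal. Higher dimensions and the $p$-Stokes system are not treated. For the latter the pressure destroys \eqref{eq:cordes}.

Section~\ref{sec:main} contains the setting and the general theorem. The linear estimates are proved in Section~\ref{sec:linear}. Section~\ref{sec:hom} treats the homogeneous system on balls and half-balls, first for quadratic growth and then in general. Curved boundaries and data are handled by comparison in Section~\ref{sec:global}. The facts on N-functions that we use are gathered in Appendix~\ref{sec:app}.

\section{Objective and main result}\label{sec:main}

\subsection{Admissible N-functions}

We write $a\lesssim b$ if $a\le cb$ with an absolute constant $c$, and $a\eqsim b$ if also $b\lesssim a$. Norms of tensors are Euclidean and $(\nabla u)_{ij}=\partial_ju_i$. Since $\partial_j\partial_ku_i=\partial_j(\eps u)_{ik}+\partial_k(\eps u)_{ij}-\partial_i(\eps u)_{jk}$, we have
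\[
|\nabla\eps u|\le|\nabla^2u|\le3|\nabla\eps u|.
\]
The letter $G$ always stands for either $\R^3$ or $\R^3_+=\{x_3>0\}$. Conditions on $\partial G$ are void if $G=\R^3$. Balls $B_r$ without a specified center are centered at the origin, and $B_r^+=B_r\cap\R^3_+$.

For an N-function $\phi$ we denote by $\phi^*$ its conjugate and by $L^\phi$, $W^{1,\phi}$, $W_0^{1,\phi}$ the usual Orlicz and Orlicz--Sobolev spaces. We put
\[
A(P)\coloneqq\phi'(|P|)\frac{P}{|P|},\qquad A(0)\coloneqq0.
\]

\begin{definition}\label{def:adm}
An N-function $\phi\in C^1([0,\infty))\cap C^2((0,\infty))$ is \emph{admissible} if
\[
\sqrt2\le p(t)\coloneqq1+\frac{t\phi''(t)}{\phi'(t)}\le\frac{16}5\qquad\text{for all }t>0.
\]
It has \emph{quadratic growth} if, in addition, $\phi'(t)/t$ extends to a $C^1$-function on $[0,\infty)$ that lies between two positive constants.
\end{definition}

In the terminology of \cite{BD23}, admissible means uniformly convex with indices $\sqrt2\le p^-\le p^+\le16/5$.

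\subsection{Main result}

Let $\phi$ be admissible, $u_0\in W^{1,\phi}(\Omega;\R^3)$ and $F\in L^{\phi^*}(\Omega;\R^{3\times3})$. We study the function $u\in u_0+W^{1,\phi}_0(\Omega)$ with
\begin{equation}\label{eq:weak}
\int_\Omega A(\eps u):\nabla\psi\,dx=\int_\Omega F:\nabla\psi\,dx\qquad\text{for all }\psi\in W_0^{1,\phi}(\Omega).
\end{equation}
It exists and is unique by strict convexity and Korn's inequality \eqref{eq:korn}. The choice $\psi=u-u_0$ gives
\begin{equation}\label{eq:energy}
\int_\Omega\phi(|\nabla u|)\,dx\lesssim\int_\Omega\phi^*(|F|)+\phi(|\nabla u_0|)\,dx.
\end{equation}

\begin{theorem}\label{thm:orlicz}
Let $\Omega\subset\R^3$ be a bounded domain, let $\phi$ be admissible and let $u$ be the solution of \eqref{eq:weak}.
\begin{enumerate}
\item[(a)] If $\partial\Omega$ is of class $C^1$, then for every $1<q<\infty$
\[
\int_\Omega\phi(|\nabla u|)^q\,dx\le c(q,\Omega)\int_\Omega\big(\phi^*(|F|)+\phi(|\nabla u_0|)\big)^q\,dx.
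\]
\item[(b)] For every $\beta\in(0,1)$ there is $\alpha=\alpha(\beta)>0$ with the following property. If $\partial\Omega$ is of class $C^{1,\beta}$ and $F,\nabla u_0\in C^{0,\beta}(\overline\Omega)$, then $u\in C^{1,\alpha}(\overline\Omega)$ and
\[
\phi\big(\|\nabla u\|_{C^{0,\alpha}(\overline\Omega)}\big)\le c(\beta,\Omega)\Big(\phi^*\big(\|F\|_{C^{0,\beta}(\overline\Omega)}\big)+\phi\big(\|\nabla u_0\|_{C^{0,\beta}(\overline\Omega)}\big)\Big).
\]
\end{enumerate}
\end{theorem}

As $\phi^*(|A(\eps u)|)\lesssim\phi(|\nabla u|)$, part (a) also controls the stress.

\section{Weighted estimates for the linear system}\label{sec:linear}

This section deals with the operator $Lu=\dv\eps u=\frac12(\Delta u+\nabla\dv u)$.

\begin{proposition}\label{pro:linear}
Let $u\in C_c^\infty(\overline G;\R^3)$ with $u=0$ on $\partial G$. Then
\begin{equation}\label{eq:unweighted}
\int_G|\nabla\eps u|^2\,dx\le2\int_G|Lu|^2\,dx.
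\end{equation}
If moreover $u$ vanishes near the origin, then
\begin{equation}\label{eq:weighted}
\int_G\frac{|\nabla\eps u|^2}{|x|}\,dx\le\frac{17}5\int_G\frac{|Lu|^2}{|x|}\,dx.
\end{equation}
\end{proposition}

\subsection{An identity in polar coordinates}

Let $\Sigma\coloneqq G\cap S^2$ and write $x=r\omega$ with $r=e^s$, $s\in\R$ and $\omega\in\Sigma$. A subscript $s$ denotes the derivative $\partial_s=r\partial_r$. Until the end of the proof of Proposition~\ref{pro:linear} we use the scalar product
\[
(f_1,f_2)\coloneqq\int_\R\fint_\Sigma f_1\cdot f_2\,d\omega\,ds=\frac1{|\Sigma|}\int_G\frac{f_1\cdot f_2}{|x|^3}\,dx
\]
and its norm $\|\cdot\|$. Note that $(f,f_s)=0$ if $f$ has compact support. We split
\[
u=rU,\qquad U=g\,\omega+v,\qquad v\cdot\omega=0,
\]
so that $g$ and $v$ vanish on $\R\times\partial\Sigma$. We also set $\theta\coloneqq\dv u$ and $k\coloneqq x\cdot Lu$. Then
\begin{equation}\label{eq:theta}
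\theta=3g+g_s+\dv_\Sigma v.
\end{equation}
From $x\cdot u=r^2g$ and $\Delta(x\cdot u)=x\cdot\Delta u+2\theta$ we get
\begin{equation}\label{eq:g}
g_{ss}+5g_s+6g+\Delta_\Sigma g=2k+2\theta-\theta_s.
\end{equation}

\begin{lemma}\label{lem:identity}
Let $u$ be as in Proposition~\ref{pro:linear} and
\[
N\coloneqq|\nabla\eps u|^2+|\nabla\theta|^2-2|Lu|^2.
\]
Then $\int_GN\,dx=0$. If $u$ vanishes near the origin, then
\begin{equation}\label{eq:identity}
\mathcal N\coloneqq\frac1{|\Sigma|}\int_G\frac N{|x|}\,dx
=\tfrac32\|\nabla_\Sigma g\|^2-9\|g\|^2+\|\theta\|^2-3(\theta,g_s)-\tfrac32\|v_s\|^2.
\end{equation}
\end{lemma}

That $N$ is a divergence can also be read off from the identities of Behn, Cianchi, Diening and Peng reproduced in \cite[Lemma 2.1]{ISSV26}. We need a form in which the boundary terms visibly vanish.

\begin{proof}
Let $w\coloneqq\curl u$. We have $|\nabla\eps u|^2=|\nabla^2u|^2-\frac12|\nabla w|^2$. Since $\curl w=\nabla\theta-\Delta u$, we also have $2|Lu|^2-|\nabla\theta|^2=|\Delta u|^2-\frac12|\curl w|^2$. Therefore
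\[
N=\big(|\nabla^2u|^2-|\Delta u|^2\big)-\tfrac12\big(|\nabla w|^2-|\curl w|^2\big)=\dv Z_1-\tfrac12\dv Z_2,
\]
where
\[
Z_1\coloneqq\sum_i\big(\nabla^2u_i\nabla u_i-\Delta u_i\nabla u_i\big),\qquad Z_2\coloneqq(w\cdot\nabla)w.
\]
On $\{x_3=0\}$ all purely tangential derivatives of $u$ vanish in the half-space case. Hence $Z_1\cdot e_3=0$ and $w_3=0$ there, and the latter gives $Z_2\cdot e_3=0$. This proves $\int_GN\,dx=0$. It also shows that no boundary terms occur below.

Now let $u$ vanish near the origin. We have
\begin{equation}\label{eq:polar}
\begin{gathered}
(\nabla u)\omega=U+U_s,\qquad(\nabla u)^T\omega=(g+g_s)\omega+\nabla_\Sigma g-v,\\
r\Delta u=U_{ss}+3U_s+2U+\Delta_\Sigma U,
\end{gathered}
\end{equation}
where the second formula follows from $(\nabla u)^Tx=\nabla(x\cdot u)-u$. Moreover, $\|\nabla u\|^2=\|\nabla_\Sigma U\|^2+\|U\|^2+\|U_s\|^2$. Using $x\cdot Z_1=\frac12\partial_s|\nabla u|^2-r\Delta u\cdot(U+U_s)$ we obtain
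\begin{align*}
\frac1{|\Sigma|}\int_G\frac{\dv Z_1}{|x|}\,dx&=-(r\Delta u,U+U_s)=\|\nabla_\Sigma U\|^2-2\|U\|^2-2\|U_s\|^2\\
&=\|\nabla u\|^2-3\|U\|^2-3\|U_s\|^2.
\end{align*}
Since $Z_2=\dv(w\otimes w)$, two integrations by parts give
\[
\frac1{|\Sigma|}\int_G\frac{\dv Z_2}{|x|}\,dx=3\|w\cdot\omega\|^2-\|w\|^2=2\|w\|^2-3\|w\times\omega\|^2.
\]
Thus
\begin{equation}\label{eq:N1}
\mathcal N=\|\nabla u\|^2-\|w\|^2+\tfrac32\|w\times\omega\|^2-3\|U\|^2-3\|U_s\|^2.
\end{equation}
Next, $|\nabla u|^2-|w|^2=\theta^2+\dv\big((u\cdot\nabla)u-\theta u\big)$. Integrating this against $|x|^{-3}$ and using \eqref{eq:polar} yields
\[
\|\nabla u\|^2-\|w\|^2=\|\theta\|^2+3\|g\|^2+3(v,\nabla_\Sigma g)-3\|v\|^2-3(\theta,g).
\]
Furthermore, $w\times\omega=(\nabla u-(\nabla u)^T)\omega=2v+v_s-\nabla_\Sigma g$, so that
\[
\|w\times\omega\|^2=4\|v\|^2+\|v_s\|^2+\|\nabla_\Sigma g\|^2-4(v,\nabla_\Sigma g)+2(v,\nabla_\Sigma g_s).
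\]
With these two formulas \eqref{eq:N1} becomes
\[
\mathcal N=\tfrac32\|\nabla_\Sigma g\|^2+\|\theta\|^2-3(\theta,g)-3\|g_s\|^2-\tfrac32\|v_s\|^2-3\big(v,\nabla_\Sigma(g-g_s)\big).
\]
By \eqref{eq:theta} the last term equals
\[
3(\theta-3g-g_s,\,g-g_s)=3(\theta,g)-3(\theta,g_s)-9\|g\|^2+3\|g_s\|^2,
\]
and \eqref{eq:identity} follows.
\end{proof}

\subsection{Expansion in spherical harmonics}

Once the favourable term $-\frac32\|v_s\|^2$ is dropped, only the scalar functions $g$ and $\theta$ remain in \eqref{eq:identity}. They are coupled by \eqref{eq:g}. The next lemma treats a single angular mode.

\begin{lemma}\label{lem:ode}
Let $\ell\ge2$ be an integer and $M\coloneqq\ell(\ell+1)-6$. Put $b\coloneqq\frac92$ if $\ell=3$ and $b\coloneqq1$ otherwise. If $\gamma,\vartheta\in C_c^\infty(\R)$ and
\[
\gamma''+5\gamma'-M\gamma=2h+2\vartheta-\vartheta',
\]
then
\[
\int_\R\tfrac32M\gamma^2-3\vartheta\gamma'\,ds\le\int_\R\tfrac97h^2+b\vartheta^2+(\vartheta')^2\,ds.
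\]
\end{lemma}

\begin{proof}
We apply the Fourier transform and put $P\coloneqq-M-\tau^2+5i\tau$, so that $2\hat h=P\hat\gamma-(2-i\tau)\hat\vartheta$. The right-hand side minus the left-hand side, multiplied by $\frac{28}9$, is the integral over $\tau\in\R$ of the Hermitian form $a_{11}|\hat\gamma|^2+2\operatorname{Re}(a_{12}\hat\gamma\overline{\hat\vartheta})+a_{22}|\hat\vartheta|^2$, where
\[
a_{11}=|P|^2-\tfrac{14}3M,\quad a_{12}=-P(2+i\tau)+\tfrac{14}3i\tau,\quad a_{22}=4+\tau^2+\tfrac{28}9(b+\tau^2).
\]
We have $|P|^2=M^2+(2M+25)\tau^2+\tau^4$ and
\[
|a_{12}|^2=|P|^2(4+\tau^2)-\tfrac{28}3\tau^2(10-M-\tau^2)+\tfrac{196}9\tau^2.
\]
Hence
\begin{align*}
\tfrac9{28}\big(a_{11}a_{22}-|a_{12}|^2\big)
&=M\big(bM-\tfrac{14}3b-6\big)+\big(M^2-\tfrac{55}6M+23+b(2M+25)\big)\tau^2\\
&\quad+(2M+b+22)\tau^4+\tau^6.
\end{align*}
The constant term is zero for $\ell=2$, where $M=0$, and for $\ell=3$, where $M=6$. It is positive for $\ell\ge4$, where $M\ge14$. The other coefficients are positive because $(55/12)^2<23$. As $a_{22}>0$, the form is nonnegative.
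\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:linear}]
Estimate \eqref{eq:unweighted} follows from $\int_GN\,dx=0$. For \eqref{eq:weighted} it is enough to show
\begin{equation}\label{eq:goal}
\mathcal N\le\tfrac75\|k\|^2+\|\nabla_\Sigma\theta\|^2+\|\theta_s\|^2.
\end{equation}
Indeed, the right-hand side is at most $|\Sigma|^{-1}\int_G|x|^{-1}(\frac75|Lu|^2+|\nabla\theta|^2)\,dx$.

\emph{Step 1: Removing the mean values.}
Let $Y\coloneqq\frac13$ if $G=\R^3$ and $Y\coloneqq\omega_3^2$ if $G=\R^3_+$. In both cases
\[
\Delta_\Sigma Y+6Y=2,\qquad\fint_\Sigma Y\,d\omega=\tfrac13,\qquad Y=0\text{ on }\partial\Sigma.
\]
Put $\mu(s)\coloneqq3\fint_\Sigma g\,d\omega$. By \eqref{eq:theta} the mean of $\theta$ over $\Sigma$ is $\mu+\frac13\mu'$. We can therefore write
\[
g=\mu Y+\gamma,\qquad\theta=\mu+\tfrac13\mu'+\vartheta,
\]
where $\gamma$ and $\vartheta$ have mean zero for every $s$ and $\gamma$ vanishes on $\R\times\partial\Sigma$. Then
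\begin{align*}
\tfrac32\|\nabla_\Sigma g\|^2-9\|g\|^2&=\tfrac32\|\nabla_\Sigma\gamma\|^2-9\|\gamma\|^2-\|\mu\|^2,\\
\|\theta\|^2&=\|\mu\|^2+\tfrac19\|\mu'\|^2+\|\vartheta\|^2,\\
-3(\theta,g_s)&=-\tfrac13\|\mu'\|^2-3(\vartheta,\mu'Y)-3(\vartheta,\gamma_s).
\end{align*}
With $\mathcal Q\coloneqq\frac32\|\nabla_\Sigma\gamma\|^2-9\|\gamma\|^2-3(\vartheta,\gamma_s)$, identity \eqref{eq:identity} gives
\begin{equation}\label{eq:step1}
\mathcal N\le\mathcal Q+\|\vartheta\|^2-3(\vartheta,\mu'Y)-\tfrac29\|\mu'\|^2.
\end{equation}
Equation \eqref{eq:g} turns into
\begin{equation}\label{eq:gamma}
\begin{gathered}
\gamma_{ss}+5\gamma_s+6\gamma+\Delta_\Sigma\gamma=2k-z+2\vartheta-\vartheta_s,\\
z\coloneqq\mu'\big(\tfrac13+5Y\big)+\mu''\big(\tfrac13+Y\big).
\end{gathered}
\end{equation}

\emph{Step 2: A Poincar\'e inequality.}
For $G=\R^3$ let $\mathcal H_\ell$ be the space of spherical harmonics of degree $\ell$. For $G=\R^3_+$ let it consist of the restrictions to $\Sigma$ of those that are odd in $\omega_3$. These are the eigenspaces of $-\Delta_\Sigma$ with Dirichlet conditions, the eigenvalues are $\ell(\ell+1)$, and $L^2(\Sigma)=\bigoplus_\ell\mathcal H_\ell$. A subscript $\ell$ denotes the projection onto $\mathcal H_\ell$. In both cases $\gamma_0=\vartheta_0=0$. Define
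\[
\vartheta^+\coloneqq\vartheta_3\quad\text{if }G=\R^3,\qquad\vartheta^+\coloneqq\sum_{\ell\text{ odd}}\vartheta_\ell\quad\text{if }G=\R^3_+.
\]
We claim that
\begin{equation}\label{eq:poincare}
2\|\vartheta\|^2+4\|\vartheta^+\|^2\le\|\nabla_\Sigma\theta\|^2.
\end{equation}
This is clear on the full sphere. On the hemisphere $\vartheta$ satisfies no boundary condition, and we use the rotation $J\omega=(-\omega_1,-\omega_2,\omega_3)$. It acts on $\mathcal H_\ell$ by $(-1)^{\ell+1}$, so $\vartheta^+$ is the $J$-even part of $\vartheta$. The Neumann eigenfunctions of the hemisphere are the spherical harmonics that are even in $\omega_3$, and $J$ acts on those of degree $j$ by $(-1)^j$. Since $\vartheta$ has mean zero, the Neumann expansion of $\vartheta^+$ contains only even degrees $j\ge2$, with eigenvalues at least $6$. That of $\vartheta-\vartheta^+$ contains only odd degrees, with eigenvalues at least $2$. This proves \eqref{eq:poincare}.

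\emph{Step 3: Summing the modes.}
We have $\mathcal Q=\sum_{\ell\ge1}\mathcal Q_\ell$ with
\[
\mathcal Q_\ell=\tfrac32\big(\ell(\ell+1)-6\big)\|\gamma_\ell\|^2-3(\vartheta_\ell,\partial_s\gamma_\ell).
\]
The first term satisfies $\mathcal Q_1=-6\|\gamma_1\|^2+3(\partial_s\vartheta_1,\gamma_1)\le\|\partial_s\vartheta_1\|^2$. For $\ell\ge2$ we test \eqref{eq:gamma} with an orthonormal basis of $\mathcal H_\ell$. As $\gamma$ vanishes on the boundary, the coefficients satisfy the equation in Lemma~\ref{lem:ode}, with $h$ the corresponding coefficient of $k-\frac12z$. If $\Pi$ denotes the projection onto $\bigoplus_{\ell\ge2}\mathcal H_\ell$, we arrive at
\begin{equation}\label{eq:step3}
\mathcal Q\le\tfrac97\big(\|k\|+\tfrac12\|\Pi z\|\big)^2+\|\vartheta\|^2+\tfrac72\|\vartheta^+\|^2+\|\vartheta_s\|^2.
\end{equation}

\emph{Step 4: The terms containing $\mu$.}
On the full sphere, $\Pi z=0$ and $(\vartheta,\mu'Y)=0$. On the hemisphere, $t=\omega_3$ is uniformly distributed on $(0,1)$ and $\mathcal H_1$ is spanned by the unit vector $\sqrt3\,t$. Therefore
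\begin{gather*}
\fint_\Sigma\big|\Pi(\tfrac13+5Y)\big|^2=\tfrac{56}9-3\big(\tfrac{17}{12}\big)^2=\tfrac{29}{144},\qquad
\fint_\Sigma\big|\Pi(\tfrac13+Y)\big|^2=\tfrac8{15}-3\big(\tfrac5{12}\big)^2=\tfrac1{80},
\end{gather*}
and $\fint_\Sigma|Y-\frac13|^2=\frac4{45}$. Since $\int_\R\mu'\mu''\,ds=0$, we get $\|\Pi z\|^2\le\frac{29}{144}\|\mu'\|^2+\frac1{80}\|\mu''\|^2$ in both cases. The Cauchy--Schwarz inequality and $\frac57+\frac4{63}=\frac79$ now give
\begin{equation}\label{eq:step4a}
\tfrac97\big(\|k\|+\tfrac12\|\Pi z\|\big)^2\le\tfrac75\|k\|^2+\tfrac{63}{16}\|\Pi z\|^2\le\tfrac75\|k\|^2+\tfrac45\|\mu'\|^2+\tfrac19\|\mu''\|^2.
\end{equation}
As $Y$ is $J$-even and $\vartheta$ has mean zero, we also have
\begin{equation}\label{eq:step4b}
3|(\vartheta,\mu'Y)|=3\big|\big(\vartheta^+,\mu'(Y-\tfrac13)\big)\big|\le\tfrac2{\sqrt5}\|\vartheta^+\|\|\mu'\|\le\tfrac12\|\vartheta^+\|^2+\tfrac25\|\mu'\|^2.
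\end{equation}
We insert \eqref{eq:step3}, \eqref{eq:step4a} and \eqref{eq:step4b} into \eqref{eq:step1}. Because $\frac45+\frac25-\frac29<1$, the result is
\[
\mathcal N\le\tfrac75\|k\|^2+\big(2\|\vartheta\|^2+4\|\vartheta^+\|^2\big)+\big(\|\vartheta_s\|^2+\|\mu'\|^2+\tfrac19\|\mu''\|^2\big).
\]
The last bracket equals $\|\theta_s\|^2$. Together with \eqref{eq:poincare} this proves \eqref{eq:goal}.
\end{proof}

\subsection{Beyond the critical weight}

We denote by $\|\cdot\|_\nu$ the norm of $L^2(G,|x|^{-\nu}dx)$. In particular, $\|\cdot\|_0$ is the norm of $L^2(G)$.

\begin{lemma}\label{lem:S}
There are absolute constants $\alpha_0\in(0,\frac12)$ and $K<2+\sqrt2$ and a linear operator $S\colon L^2(G;\R^3)\to L^2(G;\R^{3\times3\times3})$ such that
\[
\|Sh\|_0^2\le2\|h\|_0^2,\qquad\|Sh\|_{1+2\alpha_0}^2\le K\|h\|_{1+2\alpha_0}^2.
\]
Moreover, $S(Lw)=\nabla\eps w$ for all $w\in W^{2,2}(G)$ with zero trace on $\partial G$.
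\end{lemma}

\begin{proof}
Let $\mathcal W$ be the space of $w\in L^6(G)$ with $\nabla w\in W^{1,2}(G)$ and zero trace. Estimate \eqref{eq:unweighted} extends to $\mathcal W$. To see this, cut off at infinity and mollify, in the half-space after an odd extension.

Let $h\in C_c^\infty(G\setminus\{0\})$. The Lax--Milgram lemma provides a solution $w\in L^6(G)$ of $Lw=h$ with $\nabla w\in L^2(G)$ and zero trace. By the classical estimates on balls and half-balls for strongly elliptic systems with constant coefficients \cite{ADN64}, we have $\nabla w\in W^{m,2}(G)$ for all $m$. So $w\in\mathcal W$, $w$ is smooth on $\overline G$, and $\nabla w$ and $\nabla^2w$ are bounded. We set $Sh\coloneqq\nabla\eps w$ and extend $S$ to $L^2$ by \eqref{eq:unweighted}. The same estimate, applied to differences, shows that $S(Lw)=\nabla\eps w$ for all $w\in\mathcal W$.

Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ near $0$, and for $T\ge1$ let $\chi_T(x)\coloneqq\chi(T^{-1}\log|x|)$. With $h$ and $w$ as above, \eqref{eq:weighted} applies to $w_T\coloneqq\chi_T(w-w(0))$. Since $w$ is Lipschitz, $|\nabla^2w_T-\chi_T\nabla^2w|\le c(w)/(T|x|)$. This difference is supported in $\{e^{-T}\le|x|\le e^T\}$, so its norm $\|\cdot\|_1$ is $O(T^{-1/2})$. Letting $T\to\infty$ we find
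\begin{equation}\label{eq:S1}
\|Sh\|_1^2\le\tfrac{17}5\|h\|_1^2.
\end{equation}
By density this holds for all $h\in L^2(G)$.

We next show that $\|Sh\|_2\lesssim\|h\|_2$, that is, $S$ is bounded for the weight $|x|^{-2}$. Suppose that $h$ vanishes on $G\cap B_R$. We subtract from $w$ a suitable affine map that vanishes on $\partial G$. Then the classical local estimates and Poincar\'e's inequality give
\[
\sup_{G\cap B_{R/2}}|Sh|\lesssim R^{-3/2}\|\nabla^2w\|_{L^2(G\cap B_R)}\lesssim R^{-3/2}\|h\|_0.
\]
Again this extends to $h\in L^2(G)$ vanishing on $G\cap B_R$. For general $h$ let $G_j\coloneqq G\cap\{2^j\le|x|<2^{j+1}\}$ and $h_j\coloneqq h\mathbf 1_{G_j}$. Using the last bound for $i\le j-2$ and the $L^2$-bound for $i>j-2$, we get
\[
2^{-i}\|Sh_j\|_{L^2(G_i)}\lesssim2^{-|i-j|/2}\,2^{-j}\|h_j\|_0\qquad\text{for all }i,j\in\mathbb Z.
\]
Young's inequality for sequences yields $\|Sh\|_2^2\le c\|h\|_2^2$ with an absolute $c$.

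By interpolation with change of measure \cite{SW58}, this bound and \eqref{eq:S1} imply
\[
\|Sh\|_{1+2\alpha}^2\le\big(\tfrac{17}5\big)^{1-2\alpha}c^{2\alpha}\|h\|^2_{1+2\alpha}\qquad\text{for }0<\alpha<\tfrac12.
\]
Since $\frac{17}5<2+\sqrt2$, it remains to choose $\alpha=\alpha_0$ small.
\end{proof}

\section{The homogeneous system}\label{sec:hom}

The purpose of this section is the following estimate on balls and half-balls. Throughout, $\alpha_0$ is the exponent from Lemma~\ref{lem:S}.

\begin{proposition}\label{pro:hom}
Let $\phi$ be admissible. Let $u\in W^{1,\phi}(G\cap B_r)$ be a weak solution of $\dv A(\eps u)=0$ whose trace on $\partial G\cap B_r$ is affine. Then
\begin{equation}\label{eq:hom}
\sup_{G\cap B_{r/2}}|\nabla u|+r^{\alpha_0}[\nabla u]_{C^{0,\alpha_0}(G\cap B_{r/2})}\lesssim\fint_{G\cap B_r}|\nabla u|\,dx.
\end{equation}
\end{proposition}

\subsection{A differential inequality}

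We start with the algebraic fact behind \eqref{eq:cordes}.

\begin{lemma}\label{lem:pointwise}
Let $\sqrt2\le p\le\frac{16}5$. Let $E\in\R^{3\times3}$ be symmetric with $|E|=1$, and let $X=(X_{ijk})\in\R^{3\times3\times3}$ be symmetric in $i$ and $j$. Put
\[
\tau_k\coloneqq\sum_{i,j}E_{ij}X_{ijk},\qquad d_i\coloneqq\sum_jX_{ijj}.
\]
If $d+(p-2)E\tau=0$, then $(2+\sqrt2)|d|^2\le|X|^2$.
\end{lemma}

\begin{proof}
After a rotation, $E=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$, and $m_k\coloneqq\lambda_k^2\in[0,1]$. We have $\tau_k=X\cdot P^k$ and $d_k=X\cdot Q^k$, where
\[
P^k_{ijl}\coloneqq E_{ij}\delta_{kl},\qquad Q^k_{ijl}\coloneqq\tfrac12(\delta_{ik}\delta_{jl}+\delta_{jk}\delta_{il}).
\]
These tensors satisfy $P^k\cdot P^l=\delta_{kl}$, $P^k\cdot Q^l=\lambda_k\delta_{kl}$ and $Q^k\cdot Q^l=2\delta_{kl}$. Projecting $X$ onto their span and using $d_k=-(p-2)\lambda_k\tau_k$, we obtain
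\[
|X|^2\ge\sum_k\frac{2\tau_k^2-2\lambda_k\tau_kd_k+d_k^2}{2-m_k}=\sum_k\frac{2+p(p-2)m_k}{2-m_k}\,\tau_k^2.
\]
On the other hand, $|d|^2=(p-2)^2\sum_km_k\tau_k^2$. So it suffices to check that
\begin{equation}\label{eq:alg}
2+p(p-2)m\ge(2+\sqrt2)(p-2)^2\,m(2-m)\qquad\text{for }m\in[0,1].
\end{equation}
For $p\le2$ the left-hand side is at least $1+(p-1)^2$, while $m(2-m)\le1$. The quotient $(1+(p-1)^2)/(2-p)^2$ increases on $[1,2)$ and equals $2+\sqrt2$ at $p=\sqrt2$. This gives \eqref{eq:alg}. For $2<p\le\frac{16}5$ we use
\[
2+p(p-2)m-\tfrac12p^2m(2-m)=\tfrac12(2-pm)^2\ge0
\]
together with $\frac{p^2}{2(p-2)^2}\ge\frac{32}9>2+\sqrt2$.
\end{proof}

The next lemma uses no equation, only the inequality \eqref{eq:cordes}.

\begin{lemma}\label{lem:cordes}
Let $u\in W^{1,1}(G\cap B_r)$ belong to $W^{2,2}(G\cap B_{r'})$ for all $r'<r$ and have affine trace on $\partial G\cap B_r$. If \eqref{eq:cordes} holds almost everywhere, then so does \eqref{eq:hom}.
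\end{lemma}

\begin{proof}
By \eqref{eq:cordes} we can write $Lu=\mathcal B\,\nabla\eps u$ with a measurable field $\mathcal B$ of linear maps of norm at most $(2+\sqrt2)^{-1/2}$. We extend $\mathcal B$ by zero. Put
\[
\mathcal E(x,\rho)\coloneqq\int_{G\cap B_\rho(x)}|\nabla^2u|^2\,dy.
\]

\emph{Step 1.} Let $B_R(x)\Subset B_r$ be either contained in $G$ or centered on $\partial G$. We claim that for $\rho\le R$
\begin{equation}\label{eq:decay}
\mathcal E(x,\rho)\lesssim\Big(\frac\rho R\Big)^{1+2\alpha_0}\mathcal E(x,R),\qquad
\mathcal E\Big(x,\frac R2\Big)\lesssim\frac1{R^2}\int_{G\cap B_R(x)}|\nabla u|^2\,dy.
\end{equation}
By translation and scaling we may assume $B_R(x)=B_1$, where in the first case $G$ is replaced by $\R^3$. Let $\zeta\in C_c^\infty(B_1)$ be equal to $1$ on $B_{1/2}$, and let $l$ be any affine map that agrees with $u$ on $\partial G\cap B_1$. Set $w\coloneqq\zeta(u-l)$ and $h\coloneqq Lw$. Then $\nabla\eps w=Sh$ and
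\[
h=\mathcal BSh+h_0,\qquad|h_0|\lesssim\big(|u-l|+|\nabla(u-l)|\big)\mathbf 1_{B_1\setminus B_{1/2}}.
\]
By Lemma~\ref{lem:S} the operator $\mathcal BS$ is a strict contraction for $\|\cdot\|_0$, whence $h=\sum_{j\ge0}(\mathcal BS)^jh_0$. It is also a strict contraction for $\|\cdot\|_{1+2\alpha_0}$, and $h_0$ vanishes near the origin. Hence the series converges in this norm as well, and
\[
\int_{G\cap B_{1/2}}\frac{|\nabla^2u|^2}{|y|^{1+2\alpha_0}}\,dy\lesssim\|h_0\|_{1+2\alpha_0}^2\lesssim\|u-l\|^2_{W^{1,2}(G\cap B_1)}.
\]
We can choose $l$ such that the right-hand side is $\lesssim\mathcal E(0,1)$. This is Poincar\'e's inequality: in the half-ball, $u-l$ and its tangential derivatives have zero trace on the flat part, while $\partial_3l$ is free. We can also choose $l$ such that it is $\lesssim\int_{G\cap B_1}|\nabla u|^2\,dy$. In the half-ball we take $\partial_3l=0$ for this and bound $|\nabla l|$ by the trace theorem. The two choices give \eqref{eq:decay}.

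\emph{Step 2.} Now let $x\in\overline G$ be arbitrary, $B_R(x)\Subset B_r$ and $\rho\le R/16$. We claim that
\begin{equation}\label{eq:morrey}
\mathcal E(x,\rho)\lesssim\Big(\frac\rho R\Big)^{1+2\alpha_0}\frac1{R^2}\int_{G\cap B_R(x)}|\nabla u|^2\,dy.
\end{equation}
If $B_{R/8}(x)\subset G$, we apply \eqref{eq:decay} to this ball. Otherwise let $x_0$ be the projection of $x$ onto $\partial G$ and $\rho'\coloneqq\max\{\rho,x_3\}\le R/8$. Then \eqref{eq:decay} gives
\[
\mathcal E(x,\rho)\lesssim\Big(\frac\rho{\rho'}\Big)^{1+2\alpha_0}\mathcal E(x_0,2\rho')\lesssim\Big(\frac\rho R\Big)^{1+2\alpha_0}\mathcal E\Big(x_0,\frac R4\Big),
\]
and \eqref{eq:morrey} follows since $B_{R/2}(x_0)\subset B_R(x)$.

By Poincar\'e's inequality and Campanato's criterion \cite{Cam63}, \eqref{eq:morrey} implies that $\nabla u$ is locally $\alpha_0$-H\"older continuous on $\overline G\cap B_r$, with
\begin{equation}\label{eq:L2}
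\sup_{G\cap B_{R/2}(x)}|\nabla u|+R^{\alpha_0}[\nabla u]_{C^{0,\alpha_0}(G\cap B_{R/2}(x))}\lesssim\bigg(\fint_{G\cap B_R(x)}|\nabla u|^2\,dy\bigg)^{1/2}.
\end{equation}

\emph{Step 3.} Let $r'=\frac78r$ and $m\coloneqq\sup_{x\in G\cap B_{r'}}(r'-|x|)^3|\nabla u(x)|<\infty$. Estimate \eqref{eq:L2} with $R=\frac12(r'-|x|)$ gives $|\nabla u(x)|^2\lesssim R^{-6}m\int_{G\cap B_r}|\nabla u|\,dy$. Hence $m\lesssim\int_{G\cap B_r}|\nabla u|\,dy$. This bounds $|\nabla u|$ on $G\cap B_{3r/4}$ by the right-hand side of \eqref{eq:hom}. Another application of \eqref{eq:L2}, with $R=r/4$, completes the proof.
\end{proof}

\subsection{Systems with quadratic growth}\label{sec:quadratic}

\begin{proof}[Proof of Proposition~\ref{pro:hom} for $\phi$ with quadratic growth]
In this case $A$ is of class $C^1$, Lipschitz and strongly monotone. We recall why $u\in W^{2,2}(G\cap B_{r'})$ for $r'<r$. Difference quotients and Korn's inequality in $L^2$ give $\partial_iu\in W^{1,2}(G\cap B_{r'})$, for all $i$ if $G=\R^3$ and for $i=1,2$ if $G=\R^3_+$. Here one uses that tangential difference quotients of $u$ are constant on $\partial G$. In the half-space case the system then shows $A(\eps u)e_3\in W^{1,2}(G\cap B_{r'})$. For fixed $\partial_1u$ and $\partial_2u$ the map $\partial_3u\mapsto A(\eps u)e_3$ is strongly monotone, with a uniform constant. So $\partial_3u$ is a Lipschitz function of $(\partial_1u,\partial_2u,A(\eps u)e_3)$ and lies in $W^{1,2}(G\cap B_{r'})$ too.

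We may thus expand $\dv A(\eps u)=0$ by the chain rule. Where $t\coloneqq|\eps u|>0$, we divide by $\phi'(t)/t$ and obtain
\[
Lu+(p(t)-2)\,\frac{\eps u}{t}\,\nabla t=0.
\]
Lemma~\ref{lem:pointwise} with $E=\eps u/t$ and $X_{ijk}=\partial_k(\eps u)_{ij}$ gives \eqref{eq:cordes} at these points. Almost everywhere on $\{\eps u=0\}$ both sides of \eqref{eq:cordes} vanish. The claim now follows from Lemma~\ref{lem:cordes}. In particular, the constant in \eqref{eq:hom} does not depend on $\phi$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Proposition~\ref{pro:hom} in the general case]
Let $U\coloneqq G\cap B_r$ and let $l$ be an affine map that agrees with $u$ on $\partial G\cap B_r$. Odd reflection of $u-l$, dilation and mollification provide $v_j\in C^\infty(\overline U)$ with $v_j=l$ on $\partial G\cap B_r$ and $v_j\to u$ in $W^{1,\phi}(U)$. By Lemma~\ref{lem:approx} there are admissible N-functions $\phi_j$ with quadratic growth such that $\phi_j'(1)=\phi'(1)$ and $|\phi_j-\phi|\le1/j$ on $[0,j+\|\nabla v_j\|_{L^\infty}]$.

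Let $u_j$ minimize $\int_U\phi_j(|\eps\,\cdot\,|)\,dx$ in $v_j+W^{1,2}_0(U)$. Comparison with $v_j$ gives
\begin{equation}\label{eq:limsup}
\limsup_{j\to\infty}\int_U\phi_j(|\eps u_j|)\,dx\le\int_U\phi(|\eps u|)\,dx.
\end{equation}
By \eqref{eq:korn}, applied to $u_j-v_j$, the integrals $\int_U\phi_j(|\nabla u_j|)\,dx$ are bounded. Since $\phi_j(t)\gtrsim\phi'(1)t^{\sqrt2}$ for $t\ge1$, a subsequence of $u_j$ converges weakly in $W^{1,\sqrt2}(U)$ to some $u^*$ with the same trace as $u$.

Section~\ref{sec:quadratic} applies to $u_j$ on $U$ and on every ball in $U$. Hence $\nabla u_j\to\nabla u^*$ locally uniformly in $U$, and therefore in $L^1(U)$. In particular, $u^*$ satisfies \eqref{eq:hom}. Fatou's lemma and \eqref{eq:limsup} show that $u^*\in u+W_0^{1,\phi}(U)$ and $\int_U\phi(|\eps u^*|)\,dx\le\int_U\phi(|\eps u|)\,dx$. As $u$ is the unique minimizer in this class, $u^*=u$.
\end{proof}

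\section{Global regularity}\label{sec:global}

We now deduce Theorem~\ref{thm:orlicz} from Proposition~\ref{pro:hom}. The arguments follow the comparison method of Caffarelli and Peral \cite{CP98}, with an exit time covering as in \cite{AM07}, and Campanato's approach to H\"older estimates. In this section $u$ is the solution of \eqref{eq:weak}.

\subsection{Flattening of the boundary and comparison}

Let $\partial\Omega$ be of class $C^1$. Then there are $r_0\in(0,1)$ and a nondecreasing function $\sigma\colon(0,r_0]\to(0,1]$ with $\sigma(r)\to0$ as $r\to0$ such that the following holds. Every boundary point can be moved to the origin by a rigid motion in such a way that
\begin{equation}\label{eq:graph}
\begin{gathered}
\Omega\cap B_{30r_0}=\{x_3>b(x')\}\cap B_{30r_0},\\
b(0)=0,\qquad|\nabla b(x')|\le\sigma(r)\quad\text{for }|x'|\le30r,\ r\le r_0.
\end{gathered}
\end{equation}
Here $x'=(x_1,x_2)$. For a $C^{1,\beta}$-domain we can take $\sigma(r)\le c(\Omega)r^\beta$. The system keeps its form under rigid motions, provided $u$, $u_0$ and $F$ are rotated along with the domain.

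\begin{lemma}\label{lem:comparison}
Let $x\in\overline\Omega$, $r\le r_0$ and $F_0,Q_0\in\R^{3\times3}$. Write $\Omega_\rho\coloneqq\Omega\cap B_\rho(x)$ and
\begin{align*}
E&\coloneqq r^{-3}\int_{\Omega_{30r}}\phi(|\nabla u|)+\phi(|\nabla u_0|)\,dy,\\
D&\coloneqq r^{-3}\int_{\Omega_{30r}}\phi^*(|F-F_0|)+\phi(|\nabla u_0-Q_0|)\,dy.
\end{align*}
Then there is $H\in C^{0,\alpha_0}(\overline{\Omega_r};\R^{3\times3})$ such that for all $\eta\in(0,1]$
\begin{align}
\phi\Big(\sup_{\Omega_r}|H|+r^{\alpha_0}[H]_{C^{0,\alpha_0}(\Omega_r)}\Big)&\lesssim E+D,\label{eq:comp1}\\
r^{-3}\int_{\Omega_r}\phi(|\nabla u-H|)\,dy&\lesssim\eta E+\eta^{-7}\big(\sigma(r)^{2/5}E+D\big).\label{eq:comp2}
\end{align}
\end{lemma}

\begin{proof}
If $B_{2r}(x)\subset\Omega$, let $U\coloneqq B_{2r}(x)$, $U'\coloneqq B_r(x)$ and let $\Psi$ be the identity. Otherwise there is a boundary point in $B_{2r}(x)$. We take it as the origin in \eqref{eq:graph} and set
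\[
\Psi(y)\coloneqq(y',y_3+b(y')),\qquad U\coloneqq B_{12r}^+,\qquad U'\coloneqq B_{6r}^+.
\]
In both cases $\det\nabla\Psi=1$, $|\nabla\Psi-I|\le\sigma\coloneqq\sigma(r)$ on $U$, and $\Psi$ and $\Psi^{-1}$ are $2$-Lipschitz. Moreover, $\Omega_r\subset\Psi(U')$ and $\Psi(U)\subset\Omega_{30r}$.

Let $\tilde u\coloneqq u\circ\Psi$ and $w(y)\coloneqq u_0(\Psi(y))-Q_0y$. We may replace $F$ by $F-F_0$ in \eqref{eq:weak}. A change of variables then gives
\begin{equation}\label{eq:flat}
\int_UA(\eps\tilde u):\nabla\psi\,dy=\int_UR:\nabla\psi\,dy\qquad\text{for all }\psi\in W_0^{1,\phi}(U),
\end{equation}
where
\[
R\coloneqq A(\eps\tilde u)-\big((A(\eps u)-F+F_0)\circ\Psi\big)(\nabla\Psi)^{-T}.
\]
We have $|\nabla\tilde u-(\nabla u)\circ\Psi|\le\sigma|\nabla u|\circ\Psi$. Together with \eqref{eq:holderA} this gives
\[
|R|\lesssim\big(\sigma^{2/5}\phi'(|\nabla u|)+|F-F_0|\big)\circ\Psi.
\]
Similarly, $|\nabla w|\le(\sigma|\nabla u_0|+|\nabla u_0-Q_0|)\circ\Psi$. By convexity and \eqref{eq:basic} it follows that
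\[
D'\coloneqq\fint_U\phi^*(|R|)+\phi(|\nabla w|)\,dy\lesssim\sigma^{2/5}E+D.
\]

Let $h$ minimize $\int_U\phi(|\eps\,\cdot\,|)\,dy$ in $\tilde u-w+W_0^{1,\phi}(U)$. Minimality and \eqref{eq:korn} give $\fint_U\phi(|\nabla h|)\,dy\lesssim E+D'$. In the boundary case, $h(y)=Q_0y$ on the flat part of $\partial U$. So Proposition~\ref{pro:hom} applies to $h$. By Jensen's inequality, $H\coloneqq(\nabla h)\circ\Psi^{-1}$ satisfies \eqref{eq:comp1}.

We test \eqref{eq:flat} and the system for $h$ with $\psi\coloneqq\tilde u-w-h$. Young's inequality \eqref{eq:young} with parameter $\eta^2$ yields
\begin{align*}
\fint_U\big(A(\eps\tilde u)-A(\eps h)\big):(\eps\tilde u-\eps h)\,dy
&=\fint_UR:\nabla\psi+\big(A(\eps\tilde u)-A(\eps h)\big):\nabla w\,dy\\
&\lesssim\eta^2E+\eta^{-6}D'.
\end{align*}
By \eqref{eq:distance} we get $\fint_U\phi(|\eps\tilde u-\eps h|)\,dy\lesssim\eta E+\eta^{-7}D'$. Korn's inequality for $\psi$ gives the same bound for $\fint_U\phi(|\nabla\tilde u-\nabla h|)\,dy$. Finally, replacing $\nabla\tilde u$ by $(\nabla u)\circ\Psi$ costs a term $\lesssim\sigma E$. This proves \eqref{eq:comp2}.
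\end{proof}

\subsection{Calder\'on--Zygmund estimates}

\begin{proof}[Proof of Theorem~\ref{thm:orlicz}\,(a)]
Let $\Phi\coloneqq\phi(|\nabla u|)$ and $d\coloneqq\phi^*(|F|)+\phi(|\nabla u_0|)$, both extended by zero to $\R^3$. We may assume $d\in L^q$. For $\eta\in(0,1)$, to be fixed later, choose $r_\eta\le r_0$ with $\sigma(r_\eta)^{2/5}\le\eta^8$ and put $\Phi_\eta\coloneqq\Phi+\eta^{-8}d$. We use Lemma~\ref{lem:comparison} with $F_0=Q_0=0$. Since $\Phi\lesssim\phi(|H|)+\phi(|\nabla u-H|)$ on $\Omega_r$, there is an absolute constant $c_0\ge1$ such that for $x\in\Omega$, $r\le r_\eta$ and $\lambda>0$
\begin{equation}\label{eq:good}
\fint_{B_{30r}(x)}\Phi_\eta\,dy\le\lambda\quad\Longrightarrow\quad\int_{B_r(x)}(\Phi-c_0\lambda)_+\,dy\lesssim\eta\lambda r^3.
\end{equation}

Let $\lambda>\lambda_0\coloneqq|B_{r_\eta/5}|^{-1}\int\Phi_\eta\,dy$. For almost every $x$ with $\Phi(x)>\lambda$ there is a largest radius $\rho$ such that the mean of $\Phi_\eta$ over $B_\rho(x)$ equals $\lambda$. We have $\rho<r_\eta/5$, and all larger concentric balls have mean below $\lambda$. By Vitali's lemma there are disjoint balls $B_i$ of this kind such that the $5B_i$ cover $\{\Phi>\lambda\}$ up to a null set. They satisfy $\lambda|B_i|\le2\int_{B_i}(\Phi_\eta-\lambda/2)_+\,dy$. Applying \eqref{eq:good} to the balls $5B_i$ and summing, we get
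\[
\int(\Phi-c_0\lambda)_+\,dy\lesssim\eta\int\big(\Phi-\tfrac\lambda4\big)_+\,dy+\eta\int\big(\eta^{-8}d-\tfrac\lambda4\big)_+\,dy.
\]
The quantity $I(T)\coloneqq\int_0^T\lambda^{q-2}\int(\Phi-\lambda)_+\,dy\,d\lambda$ is finite and nondecreasing in $T$. We multiply the last estimate by $\lambda^{q-2}$ and integrate over $(\lambda_0,T)$. For $\lambda\le\lambda_0$ we bound the left-hand side by $\int\Phi\,dy$. This gives
\[
I(T)\le I(c_0T)\le c(q)\,\eta\,I(T)+c(q)\lambda_0^{q-1}\int\Phi\,dy+c(q,\eta)\int d^q\,dy.
\]
Now we fix $\eta$ with $c(q)\eta\le\frac12$, absorb the first term and let $T\to\infty$. The limit of $I(T)$ is $\frac1{q(q-1)}\int\Phi^q\,dy$. By \eqref{eq:energy} and H\"older's inequality, $\lambda_0^{q-1}\int\Phi\,dy\le c(q,\Omega)\int d^q\,dy$. The claim follows.
\end{proof}

\subsection{H\"older continuity of the gradient}

\begin{proof}[Proof of Theorem~\ref{thm:orlicz}\,(b)]
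Define $T$ by $\phi(T)=\phi^*(\|F\|_{C^{0,\beta}})+\phi(\|\nabla u_0\|_{C^{0,\beta}})$. We may assume $T>0$. We replace $\phi$, $u$, $u_0$ and $F$ by $\phi(T\,\cdot\,)/\phi(T)$, $u/T$, $u_0/T$ and $TF/\phi(T)$. This preserves admissibility and \eqref{eq:weak}, and it reduces the claim to the case
\[
\phi(1)=1=\phi^*(\|F\|_{C^{0,\beta}})+\phi(\|\nabla u_0\|_{C^{0,\beta}}).
\]
In particular, $\phi(t)\ge\min\{t,t^4\}$. In the rest of the proof $c$ depends only on $\beta$ and $\Omega$.

Put $\nu\coloneqq\beta/400$ and $\kappa\coloneqq\nu\alpha_0/2$. For $x\in\overline\Omega$ and $r\le r_0$ we apply Lemma~\ref{lem:comparison} with $F_0=F(x)$, $Q_0=\nabla u_0(x)$ and $\eta=r^{\beta/20}$. We have $\sigma(r)\le cr^\beta$ and, by convexity, $D\le cr^\beta$. Part (a) with $q=3/\kappa$ and H\"older's inequality give $E\le cr^{-\kappa}$. Since $\kappa\le\beta/100$, estimate \eqref{eq:comp2} becomes
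\[
\fint_{\Omega_r}\phi(|\nabla u-H|)\,dy\le cr^{\beta/20-\kappa}\le cr^{\beta/25}.
\]
By Jensen's inequality and \eqref{eq:comp1} we conclude that
\[
\fint_{\Omega_r}|\nabla u-H|\,dy\le cr^{\beta/100}=cr^{4\nu},\qquad r^{\alpha_0}[H]_{C^{0,\alpha_0}(\Omega_r)}\le cr^{-\kappa}.
\]
For $\rho\coloneqq r^{1+\nu}$ it follows that
\[
\fint_{\Omega_\rho}|\nabla u-H(x)|\,dy\le cr^{4\nu-3\nu}+cr^{\nu\alpha_0-\kappa}\le cr^\kappa\le c\rho^{\kappa/2}.
\]
This bounds the mean oscillation of $\nabla u$ on $\Omega\cap B_\rho(x)$ for all $x\in\overline\Omega$ and $\rho\le r_0^{1+\nu}$. Moreover, $\|\nabla u\|_{L^1(\Omega)}\le c$ by \eqref{eq:energy}. Campanato's criterion gives $\|\nabla u\|_{C^{0,\alpha}(\overline\Omega)}\le c$ with $\alpha=\kappa/2$.
\end{proof}

It remains to specialize to power growth.

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Let $\phi'(t)=(\delta+t)^{p-2}t$. Then $p(t)=2+(p-2)\frac t{\delta+t}$ lies between $2$ and $p$, so $\phi$ is admissible. After decreasing $\beta$ we may assume $\beta<1-3/q$. Let $F$ be the gradient of the Newtonian potential of $f\mathbf 1_\Omega$. Then $-\dv F=f$ in $\Omega$ and $\|F\|_{C^{0,\beta}(\overline\Omega)}\le c\|f\|_{L^q(\Omega)}$. Put
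\[
T\coloneqq\delta+\|F\|_{C^{0,\beta}}^{1/(p-1)}+\|\nabla u_0\|_{C^{0,\beta}}.
\]
Since $T\ge\delta$, we have $\|F\|_{C^{0,\beta}}\le T^{p-1}\eqsim\phi'(T)$. Theorem~\ref{thm:orlicz}\,(b) and \eqref{eq:basic} therefore give $\phi(\|\nabla u\|_{C^{0,\alpha}})\le c\,\phi(T)$. By convexity, $\|\nabla u\|_{C^{0,\alpha}}\le cT$.
\end{proof}

\appendix
\section{Admissible N-functions}\label{sec:app}

\subsection{Basic properties}

Let $\phi$ be admissible. The following facts hold for all uniformly convex N-functions, with constants that depend only on the indices; see \cite{DE08} and \cite[Appendix A]{BD23}. In our range the constants are therefore absolute.

The function $\phi(t)/t^{\sqrt2}$ is nondecreasing and $\phi(t)/t^{16/5}$ is nonincreasing. Moreover,
\begin{equation}\label{eq:basic}
\phi^*(2t)\lesssim\phi^*(t),\qquad\phi(t)\eqsim t\phi'(t)\eqsim t^2\phi''(t)\eqsim\phi^*(\phi'(t)).
\end{equation}
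For $s,t\ge0$ and $\eta\in(0,1]$ we have Young's inequalities
\begin{equation}\label{eq:young}
st\le\eta\phi(s)+\eta^{-3}\phi^*(t),\qquad st\le\eta^{-3}\phi(s)+\eta\phi^*(t).
\end{equation}
For matrices $P$ and $Q$, not both zero,
\begin{equation}\label{eq:hammer}
\begin{aligned}
(A(P)-A(Q)):(P-Q)&\eqsim\phi''(|P|+|Q|)|P-Q|^2,\\
|A(P)-A(Q)|&\lesssim\phi''(|P|+|Q|)|P-Q|.
\end{aligned}
\end{equation}
Finally, for bounded open sets $U\subset\R^3$ we have Korn's inequality
\begin{equation}\label{eq:korn}
\int_U\phi(|\nabla\psi|)\,dx\lesssim\int_U\phi(|\eps\psi|)\,dx\qquad\text{for all }\psi\in W^{1,\phi}_0(U).
\end{equation}
It follows from \cite[Theorem 6.13]{DRS10}, applied on a large ball to the extension of $\psi$ by zero.

\begin{lemma}
Let $P,Q\in\R^{3\times3}$. For $\eta\in(0,1]$ we have
\begin{equation}\label{eq:distance}
\phi(|P-Q|)\lesssim\eta\,\phi(|P|+|Q|)+\eta^{-1}(A(P)-A(Q)):(P-Q).
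\end{equation}
If $|P|,|Q|\le2t$ and $|P-Q|\le\sigma t$, then
\begin{equation}\label{eq:holderA}
|A(P)-A(Q)|\lesssim\sigma^{2/5}\phi'(t).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $m\coloneqq|P|+|Q|>0$. Let $\lambda\coloneqq|P-Q|/m\le1$. By convexity,
\[
\phi(|P-Q|)\le\lambda\phi(m)\le\eta\phi(m)+\eta^{-1}\lambda^2\phi(m).
\]
So \eqref{eq:distance} follows from \eqref{eq:basic} and \eqref{eq:hammer}. Since $\frac25\le\sqrt2-1$, the function $\phi'(t)/t^{2/5}$ is nondecreasing. As $m\le4t$, we obtain
\[
|A(P)-A(Q)|\lesssim\lambda\phi'(m)\lesssim\lambda^{2/5}(m/t)^{2/5}\phi'(t)\le\sigma^{2/5}\phi'(t).\qedhere
\]
\end{proof}

\subsection{Approximation by N-functions with quadratic growth}

We use a smooth variant of the truncation in \cite[Section 4.3]{BD23}.

\begin{lemma}\label{lem:approx}
For every admissible $\phi$ there are admissible N-functions $\phi_k$ with quadratic growth such that $\phi_k'(1)=\phi'(1)$ and $\phi_k\to\phi$ locally uniformly on $[0,\infty)$.
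\end{lemma}

\begin{proof}
For $k\ge2$ let
\[
\varrho_k(t)\coloneqq\frac{1+kt}{k+t},\qquad\phi_k'(t)\coloneqq\frac{\phi'(\varrho_k(t))}{\varrho_k(t)}\,t,\qquad\phi_k(0)\coloneqq0.
\]
Then $1/k\le\varrho_k\le k$ and $\varrho_k(1)=1$. Furthermore,
\[
\frac{t\phi_k''(t)}{\phi_k'(t)}-1=\big(p(\varrho_k(t))-2\big)\frac{t\varrho_k'(t)}{\varrho_k(t)},\qquad
\frac{t\varrho_k'(t)}{\varrho_k(t)}=\frac{kt}{1+kt}-\frac t{k+t}\in[0,1].
\]
Hence $\phi_k$ is admissible and has quadratic growth. The functions $\phi_k'$ are monotone and converge pointwise to $\phi'$. Dominated convergence gives the last claim.
\end{proof}

\end{document}
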